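\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\title[Stable parallelizations and flat conformal structures]
{Stable parallelizations and flat conformal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C18; Secondary 57M50, 57R42, 57R90, 22E40}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Hy}{{\mathcal H}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\dev}{\operatorname{dev}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

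\begin{document}

\begin{abstract}
For every $n\geq 3$ we construct a closed $n$-manifold $N_n$ such that
any stably parallelizable closed $n$-manifold becomes conformally flat
after connected sum with enough copies of $N_n$. We determine, in all
these dimensions, the connected summands of closed conformally flat
manifolds. We also show that a compact conformally flat manifold with
boundary always embeds conformally in a closed one.
\end{abstract}

\maketitle

\section*{Introduction}

A Riemannian manifold is \emph{conformally flat} if its metric is
locally a multiple of a Euclidean one. Many closed manifolds carry no
such metric. The only simply connected example is the sphere, by a
theorem of Kuiper \cite{Kuiper}, and there are further obstructions
coming from the fundamental group \cite{Goldman} and from the Pontrjagin
classes, see for instance \cite{Ruffoni}. On the other hand, Kulkarni
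observed that conformal flatness is preserved by connected sums
\cite{Kulkarni}. One is thus led to ask which obstructions persist when
summands may be added. The model for an answer is the theorem of Taubes
\cite{Taubes}: every closed oriented $4$-manifold becomes \emph{half}
conformally flat after connected sum with enough copies of
$\overline{\C P}{}^2$.

The best result we know in the conformally flat case is due to Kapovich
\cite{Kapovich}. Motivated by Taubes' theorem, he proved that for every
closed spin $4$-manifold $M$ there is a closed manifold $N$ such that
$M\# N$ is conformally flat. A three dimensional version had been
obtained by Hwang \cite{Hwang}. Two questions are left open by this
work. Is there such a theorem in dimensions $n\geq5$? And can the added
summand be built, as in Taubes' theorem, from copies of a single manifold
which does not depend on $M$? To our knowledge the second question was
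open in every dimension $n\geq 3$. We answer both affirmatively.

Stable parallelizations also appear in the work of Matthey, Pitsch and Scherer on
the Bloch invariant \cite{MPS}. For a hyperbolic manifold, equipped with
its flat holonomy bundle, they use a stable parallelization to replace
the ordinary fundamental class by a class in stable homotopy. We allow
the parallelization to be twisted by the flat bundle. A flat bundle $\xi$
with structure group $O^+(n+1,1)$ splits into a timelike line and a
spacelike bundle $\xi^+$, and a flat conformal structure identifies the
tangent bundle stably with $\xi^+$. We show that, up to connected sums,
nothing more than such a \emph{twisted stable parallelization} is needed.

For closed manifolds this takes the following form. We write $kN$ for the
connected sum of $k$ copies of $N$.

\medskip

{\bf Theorem~A.}
{\it For every $n\geq3$ there is a closed, connected, oriented,
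conformally flat $n$-manifold $N_n$ with the following property. Let $M$
be a closed connected $n$-manifold whose tangent bundle is stably
isomorphic to $\xi^+$ for some flat $O^+(n+1,1)$-bundle $\xi$. Then
$M\# kN_n$ is conformally flat for all sufficiently large $k$.

The hypothesis holds if $M$ is stably parallelizable, and it always holds
if $n=3$. It is necessary if $M$ is simply connected, and also if $M$ is
orientable and $n\not\equiv 1,2 \pmod 8$.}

\medskip

If the added summand is arbitrary, the top cell of $M$ plays no role and
the answer is complete in all dimensions.

\medskip

{\bf Theorem~B.}
{\it Let $n\geq3$. Every compact conformally flat $n$-manifold with
boundary embeds conformally in a closed conformally flat $n$-manifold.
For a closed connected $n$-manifold $M$ the following are equivalent:
\begin{enumerate}
\item $M\# N$ is conformally flat for some closed manifold $N$;
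\item $M-\{pt\}$ is conformally flat;
\item over $M-\{pt\}$ the tangent bundle is stably isomorphic to $\xi^+$
for some flat $O^+(n+1,1)$-bundle $\xi$.
\end{enumerate}
In particular $(1)$ holds for every almost parallelizable manifold.}

\medskip

For $n=4$ the last sentence is Kapovich's theorem. The same method shows
that the fundamental class in stable homotopy is the only obstruction to
bounding a conformally flat manifold, see Theorem~\ref{filling}.

Several ideas in the proofs are borrowed. Like Kapovich, we start from an
immersion in Euclidean space and use a configuration of round balls. He
closes the manifold up with a reflection group. We use instead the
conformal structure on the normal bundle of a convex hypersurface, which
goes back to Thurston and to Kulkarni and Pinkall \cite{KP}, and we make
that hypersurface compact with a congruence argument in the style of
Millson \cite{Millson} and of Charney and Davis \cite{CD}. The
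back-and-forth treatment of regular homotopies is modelled on Po\'enaru's
pleating technique \cite{Poenaru}.

The article is organized as follows. Section~\ref{sec formal} recalls the
relation between conformal structures and stable parallelizations. In
Section~\ref{sec closing} we embed any compact manifold immersed in $\R^n$
in a closed conformally flat manifold. Section~\ref{sec sums} constructs
$N_n$ and proves the main statement, Theorem~\ref{main}. Theorems~A and~B
are deduced in Section~\ref{sec consequences}, and Section~\ref{sec
fillings} deals with fillings and the Bloch invariant.

\section{Parallelizations and M\"obius structures}
\label{sec formal}

In this section we fix our conventions and state the form of the
$h$-principle that we need. All manifolds are smooth and $n\geq3$.

\subsection{M\"obius structures}
\label{subsec moebius}
Let $G=O^+(n+1,1)$ be the group of isometries of Minkowski space
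$\R^{n+1,1}$ preserving the future cone. It is the isometry group of
hyperbolic space $\Hy^{n+1}$, and the conformal group of the sphere $S^n$
of future null rays. A \emph{M\"obius structure} on an $n$-manifold is a
maximal atlas with charts in $S^n$ and transition maps locally in $G$. By
Liouville's theorem this is the same as a conformal class of conformally
flat metrics. Every immersion of an $n$-manifold in $S^n$ induces one. On
a manifold with boundary, the structure is always understood to extend to
an outer collar.

One may remove two small round balls from a M\"obius manifold and
identify the two boundary spheres by a M\"obius transformation
\cite{Kulkarni}. Hence connected sums and $0$-surgeries can be performed
on M\"obius manifolds, with any choice of orientations, and without
changing the structure away from the balls.

\subsection{Formal structures}
Let $\xi$ be a flat $G$-bundle over $Q$, viewed as a vector bundle with
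fibre $\R^{n+1,1}$. Choose a future timelike section and let $\xi^+$ be
its orthogonal complement, a bundle of rank $n+1$. The choice is
contractible. The bundle $E\to Q$ of future null rays is identified with
the unit sphere bundle of $\xi^+$. Since $\xi$ is flat, $E$ has a
horizontal foliation of codimension $n$, locally defined by submersions
to $S^n$ which differ by elements of $G$. A map from an $n$-manifold to
$E$ which is transverse to this foliation therefore induces a M\"obius
structure.

\begin{definition}
A \emph{formal M\"obius structure} on an $n$-manifold $Q$ consists of a
flat $G$-bundle $\xi$, a section $s$ of $E$, and an isomorphism $F$ from
$TQ$ to the vertical tangent bundle $s^\perp\subset\xi^+$ along $s$. It
is \emph{genuine} on an open set if $F$ is the vertical part of $ds$
there.
\end{definition}

A M\"obius structure gives a genuine formal structure, by means of its
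holonomy and its developing map. A formal structure gives an isomorphism
$F\oplus s: TQ\oplus\R\to\xi^+$. The converse holds even stably.

\begin{lemma}
\label{destabilize}
Let $\xi$ be a flat $G$-bundle over an $n$-manifold $Q$. Suppose given a
stable isomorphism between $TQ$ and $\xi^+$ which, near $\partial Q$,
comes from a M\"obius structure. Then this structure extends to a formal
M\"obius structure on $Q$.
\end{lemma}

\begin{proof}
As $O/O(n+1)$ is $n$-connected, the stable isomorphism can be deformed,
relative to a neighborhood of $\partial Q$, to an isomorphism
$\Phi:TQ\oplus\R\to\xi^+$. Let $s$ be the unit vector in the direction of
$\Phi(0,1)$, and let $F$ be $\Phi|_{TQ}$ followed by the orthogonal
projection to $s^\perp$.
\end{proof}

\begin{example}
\label{three}
A stably parallelizable manifold has a formal M\"obius structure with
$\xi$ trivial. Any closed $3$-manifold has one too. Indeed, stable bundles
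over a $3$-complex are determined by $w_1$ and $w_2$, and $w_2=w_1^2$ by
Wu's formula. So we may take $\xi^+=\lambda\oplus\lambda\oplus\lambda
\oplus\R$, where $\lambda$ is the orientation line bundle.
\end{example}

\subsection{The $h$-principle}
Let $V$ be an $n$-manifold without boundary and let $E$ be a manifold
with a foliation of codimension $n$. A \emph{formal solution} is a map
$V\to E$ together with an isomorphism from $TV$ to the pull-back of the
normal bundle of the foliation. A transverse map defines a formal
solution. The following is a special case of Gromov's theorem on open
invariant relations.

\begin{theorem}[{\cite{Gromov}, \cite[Section~7.2]{EM}}]
\label{hprinciple}
Assume that $V$ has no compact component.
\begin{enumerate}
\item Let $B\subset V$ be closed, and suppose that each component of
$V-B$ contains a ray going to infinity in $V$. A formal solution which
comes from a transverse map near $B$ is homotopic, relative to a
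neighborhood of $B$, to one which comes from a transverse map.
\item Two transverse maps which are homotopic as formal solutions are
homotopic through transverse maps. \hfill\qed
\end{enumerate}
\end{theorem}

When $E=S^n$ is foliated by points, this is the Smale--Hirsch theorem for
immersions. We will also use the following remark twice.

\begin{lemma}
\label{perturb}
Let $g:\Omega\to S^n$ be an immersion of an $n$-manifold and
$\Sigma\subset\Omega$ a compact subset. If $g'$ is sufficiently
$C^1$-close to $g$, then $g'=g\circ e$ near $\Sigma$, where $e$ is a
compactly supported diffeomorphism of $\Omega$.
\end{lemma}

\begin{proof}
On a compact neighborhood of $\Sigma$, local inverses of $g$ define a map
$g^{-1}\circ g'$ which is $C^1$-close to the inclusion. Interpolate
between this map and the identity with a fixed cut-off function.
\end{proof}

\section{Closing up an immersion}
\label{sec closing}

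This section contains the geometric part of the argument. Its goal is the
following result.

\begin{theorem}
\label{closing}
Let $\delta:U\to\R^n$ be an immersion of an $n$-manifold and let
$K\subset U$ be compact. Then some neighborhood of $K$ embeds, preserving
the M\"obius structure, in a closed oriented M\"obius manifold.
\end{theorem}

\subsection{The dome over an immersion}
For a closed convex set $C\subset\Hy^{n+1}$, let $\nu C$ be the set of
unit vectors which are based on $\partial C$ and are outward normals to
supporting hyperplanes. It is closed in the unit tangent bundle. Its part
$\nu C|_\Omega$ over an open set $\Omega$ depends only on $C\cap\Omega$.
Sending a vector to the endpoint of its geodesic ray gives a
homeomorphism
\begin{equation}
\label{gauss}
\nu C\xrightarrow{\ \cong\ } S^n-\overline C .
\end{equation}
The preimage of $\zeta$ is based at the point where a growing horoball
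centered at $\zeta$ first meets $C$, see \cite[Section~1.2]{EpM}.

We use the upper half-space model, with boundary $\R^n\cup\{\infty\}$,
and identify it with the hyperboloid of the form
\[
q=x_1^2+\dots+x_{n+1}^2-\sqrt2\,x_0^2 .
\]
Let $\Oo=\Z[\sqrt2]$. A hyperplane is \emph{rational} if it is $v^\perp$
for some $v\in\Oo^{n+2}$. Such hyperplanes are dense among all
hyperplanes.

Fix a compact neighborhood $K'$ of $K$ and give $U$ the flat metric $d$
induced by $\delta$. After multiplying $\delta$ by a large constant, the
following holds for every $p$ within distance $2$ of $K'$: the map
$\delta$ sends the open ball of radius $10$ around $p$ diffeomorphically
onto the Euclidean ball of radius $10$ around $\delta(p)$.

Cover $K'$ by open balls $B_1,\dots,B_m$ which meet $K'$, have centers
$p_j$ and radii less than $1$, and are such that the hemisphere $H_j$
over $\delta(B_j)$ is rational. Write $H_j=v_j^\perp$ with
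$v_j\in\Oo^{n+2}$, and let $T_j$ be the open half-ball under $H_j$. We
say that $j$ and $k$ are \emph{adjacent}, and write $j\sim k$, if the
closures of $B_j$ and $B_k$ meet in $U$. Since $\delta$ is injective on
the ball of radius $10$ around $p_k$,
\begin{equation}
\label{transitive}
\text{if $j\sim k\sim l$ and $\partial H_j\cap\partial H_l\neq\emptyset$,
then $j\sim l$.}
\end{equation}
For a set $I$ of indices, let $C_I$ be the convex set
$\Hy^{n+1}-\bigcup_{k\in I}T_k$. For $p\in K'$ put
$I_\rho(p)=\{k \mid d(p_k,p)<\rho\}$.

\begin{lemma}
\label{dome}
There is a continuous map $p\mapsto u(p)$ from $K'$ to the unit tangent
bundle of $\Hy^{n+1}$, with base point $x(p)$, such that:
\begin{enumerate}
\item if $I_2(p)\subset I\subset I_{10}(p)$, then $u(p)$ is the vector of
$\nu C_I$ with endpoint $\delta(p)$;
\item if $k\in I_{10}(p)$ and $x(p)\in H_k$, then $k\in I_2(p)$.
\end{enumerate}
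\end{lemma}

\begin{proof}
The point $\delta(p)$ is not in the closure of $C_{I_2(p)}$, since $p$
lies in some $B_j$. So we may define $u(p)$ by (1) with $I=I_2(p)$. The
set $C_{I_2(p)}$ contains all points of height at least $1$. Hence the
first horoball at $\delta(p)$ which meets it has Euclidean diameter at
most $1$, and $|x(p)-\delta(p)|\leq1$.

If $k\in I_{10}(p)$ and $x(p)$ lies in the closure of $T_k$, then
$d(p_k,p)=|\delta(p_k)-\delta(p)|<2$. This proves (2). It also shows that
all the sets $C_I$ in (1) coincide near $x(p)$, which proves (1). Finally
the set $I=I_5(p)$ is allowed in (1) for all points close to $p$, so
continuity follows from \eqref{gauss}.
\end{proof}

\subsection{Walls and clusters}
For an integer $\ell\geq3$ let $\Gamma(\ell)$ be the principal congruence
subgroup of level $\ell$ in $SO^+(q,\Oo)$. It is torsion-free. It acts
cocompactly on $\Hy^{n+1}$, because the Galois conjugate of $q$ is
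positive definite \cite{BHC}. A \emph{wall} is a pair $(j,\gamma H_j)$
with $\gamma\in\Gamma(\ell)$, and $j$ is its \emph{label}.

\begin{lemma}
\label{congruence}
The walls form a locally finite family. If $\ell$ is large enough, then:
\begin{enumerate}
\item every wall meeting $x(K')$ is of the form $(j,H_j)$;
\item $\gamma\, x(K')\cap x(K')=\emptyset$ for all $\gamma\neq1$ in
$\Gamma(\ell)$;
\item if two walls with labels $j$ and $l$ meet, then
$\partial H_j\cap\partial H_l\neq\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
A subset of $\Oo$ which is bounded in both real embeddings is finite.
Consider the vectors $v\in\Oo^{n+2}$ with $q(v)=q(v_j)$ such that
$v^\perp$ meets a given compact set. They are bounded. Their Galois
conjugates are bounded too, since the conjugate form is definite. So they
are finite in number, and the walls are locally finite. As
$\gamma v_j\equiv v_j \pmod\ell$, we also get (1) for large $\ell$.
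Likewise only finitely many elements of $SO^+(q,\Oo)$ fail to move
$x(K')$ off itself, whence (2).

For (3), assume that $\gamma H_j$ meets $H_l$ and put
$a=\langle\gamma v_j,v_l\rangle\in\Oo$. Then $a^2\leq q(v_j)q(v_l)$, and
the conjugate inequality holds by Cauchy--Schwarz. Thus $a$ belongs to a
finite set which does not depend on $\ell$. Since
$a\equiv\langle v_j,v_l\rangle\pmod\ell$, these two numbers are equal if
$\ell$ is large. Hence $\langle v_j,v_l\rangle^2\leq q(v_j)q(v_l)$, which
means that the spheres $\partial H_j$ and $\partial H_l$ meet.
\end{proof}

We fix such an $\ell$ and write $\Gamma=\Gamma(\ell)$. Consider the walls
through a point $x\in\Hy^{n+1}$. By \eqref{transitive} and
Lemma~\ref{congruence}(3), having adjacent labels is an equivalence
relation on this finite set. Its classes are the \emph{clusters} at $x$.
A \emph{sector} of a cluster $\sigma$ is the closure of a component of
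the complement of the hyperplanes of $\sigma$. It is a convex set. Walls
in different clusters will ignore each other in what follows; this is how
we keep apart the overlapping sheets of $\delta$.

\subsection{The closed manifold}
Let $\widetilde Z$ be the set of triples $(\sigma,C,u)$, where $u$ is a
unit vector based at some point $x$, $\sigma$ is a cluster at $x$, $C$ is
a sector of $\sigma$, and $u\in\nu C$. Let $\dev(\sigma,C,u)\in S^n$ be
the endpoint of $u$. The group $\Gamma$ acts on $\widetilde Z$, and
$\dev$ is equivariant.

\begin{lemma}
\label{closed}
The set $\widetilde Z$ is naturally an $n$-manifold on which $\dev$ is a
local homeomorphism, and $Z=\widetilde Z/\Gamma$ is a closed oriented
M\"obius manifold.
\end{lemma}

\begin{proof}
Let $\Omega$ be an open ball centered at $x$ which meets only walls
through $x$. We claim that the triples based in $\Omega$ are in bijection
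with
\begin{equation}
\label{chart}
\coprod_{(\sigma,C)}\nu C|_\Omega ,
\end{equation}
where $\sigma$ runs over the clusters at $x$ and $C$ over the sectors of
$\sigma$.

Let $u\in\nu C$ be based at $y\in\Omega$, and let $\sigma_y$ be the set
of walls of $\sigma$ through $y$. It is non-empty as $y\in\partial C$. It
is a cluster at $y$, since all walls through $y$ pass through $x$. Near
$y$ the set $C$ coincides with a unique sector $C_y$ of $\sigma_y$, and
we get the triple $(\sigma_y,C_y,u)$. Conversely, let $(\sigma',C',u)$ be
a triple based at $y$. Then $\sigma'$ lies in a unique cluster $\sigma$
at $x$, and $\sigma'=\sigma_y$. The only sector of $\sigma$ which agrees
with $C'$ near $y$ is obtained by choosing, for each wall of
$\sigma-\sigma'$, the side containing $y$. This proves the claim.

These bijections preserve the vector $u$ and are compatible with passing
to a smaller ball around any point of $\Omega$. So there is a topology on
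$\widetilde Z$ for which they are homeomorphisms onto open sets. By
\eqref{gauss}, $\dev$ maps each term of \eqref{chart} homeomorphically
onto an open subset of $S^n$.

The description \eqref{chart} also shows that $\widetilde Z$ is Hausdorff
and that the projection $\widetilde Z\to\Hy^{n+1}$ is proper. This
projection is equivariant, so $\Gamma$ acts freely, properly and
cocompactly on $\widetilde Z$. The local restrictions of $\dev$ give $Z$
an atlas with transition maps in $\Gamma$, and these preserve the
orientation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closing}]
For $p\in K'$ let $\sigma(p)$ be the non-empty set of walls $(k,H_k)$
with $k\in I_2(p)$ and $x(p)\in H_k$. We check that it is a cluster. If
$k$ and $l$ are two of its labels, the hemispheres $H_k$ and $H_l$ meet,
hence so do $\delta(B_k)$ and $\delta(B_l)$. As $\delta$ is injective on
the ball of radius $10$ around $p$, we get $k\sim l$. Any wall through
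$x(p)$ has the form $(l,H_l)$ by Lemma~\ref{congruence}(1). If $l$ is
adjacent to a label of $\sigma(p)$, then $l\in I_4(p)$, and so
$l\in I_2(p)$ by Lemma~\ref{dome}(2).

Let $C(p)$ be the sector of $\sigma(p)$ lying outside the corresponding
half-balls. It coincides with $C_{I_5(p)}$ near $x(p)$. We can thus
define
\[
\iota:K'\longrightarrow\widetilde Z,\qquad
\iota(p)=(\sigma(p),C(p),u(p)).
\]
For $p'$ close to $p$, Lemma~\ref{dome} with $I=I_5(p)$ shows that
$\iota(p')$ is the point $u(p')$ of the term $\nu C(p)|_\Omega$ in
\eqref{chart}. Hence $\iota$ is continuous. Moreover
$\dev\circ\,\iota=\delta$, so $\iota$ is a local isomorphism of M\"obius
manifolds on the interior of $K'$.

Suppose finally that $\iota(p)=\gamma\,\iota(p')$. Then $\gamma=1$ by
Lemma~\ref{congruence}(2), and $\delta(p)=\delta(p')$. The clusters
$\sigma(p)$ and $\sigma(p')$ have a common label, so $d(p,p')<4$ and
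$p=p'$. Therefore $K'$ injects into $Z$.
\end{proof}

\section{M\"obius structures on connected sums}
\label{sec sums}

We now turn formal structures into genuine ones. The $h$-principle does
this outside a disc, and Theorem~\ref{closing} takes care of the disc at
the cost of a connected summand. We then run the argument a second time
to control that summand.

\subsection{Bridges and returns}
Let $\Sigma=S^{n-1}$, and let $h$ and $h'$ be immersions into $S^n$
defined near $\Sigma\times\{a\}$ and $\Sigma\times\{a'\}$ in
$\Sigma\times\R$. A \emph{bridge} from $(h,a)$ to $(h',a')$ with
\emph{summand} $X$ is a M\"obius structure on $(\Sigma\times[0,1])\#X$
which is induced by $h(x,a+t)$ near $t=0$ and by $h'(x,a'+t-1)$ near
$t=1$. Bridges can be concatenated, and their summands add up. By
uniqueness of collars, the existence of a bridge is unaffected if we
precompose $h$ or $h'$ with a diffeomorphism which fixes the given level
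pointwise and preserves its sides.

An immersion of a cylinder gives a bridge with summand $S^n$ from any
level to any higher level. The difficulty is to go back.

\begin{definition}
Let $\F$ be a class of closed, connected, oriented $n$-manifolds which
contains $S^n$ and is closed under connected sum and reversal of
orientation. We say that $\F$ \emph{has returns} if, for every immersion
$h:\Sigma\times(-1,1)\to S^n$, there are
\begin{enumerate}
\item an embedding $c:\Sigma\times[-2,2]\to\Sigma\times(-1,1)$ which
fixes $\Sigma\times\{0\}$ pointwise and preserves its sides;
\item a bridge from $(h\circ c,1)$ to $(h\circ c,-1)$ with summand in
$\F$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{homotopy}
Assume that $\F$ has returns, and let
$h_\tau:\Sigma\times(-1,1)\to S^n$, for $0\leq\tau\leq1$, be a regular
homotopy. Then there is a bridge from $(h_0,0)$ to $(h_1,0)$ with summand
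in $\F$.
\end{lemma}

\begin{proof}
Fix $\tau$, choose a return for $h_\tau$, and put $g=h_\tau\circ c$. For
$\tau'$ close to $\tau$, Lemma~\ref{perturb} gives a diffeomorphism $e$,
supported in $\Sigma\times(-\frac12,\frac12)$, such that
$h_{\tau'}\circ c=g\circ e$ near $\Sigma\times\{0\}$. The immersion
$g\circ e$ provides bridges with summand $S^n$ from $(h_{\tau'},0)$ to
$(g,1)$ and from $(g,-1)$ to $(h_{\tau'},0)$.

Inserting the return, we obtain a bridge from $(h_{\tau'},0)$ to
$(h_{\tau''},0)$ with summand in $\F$, for \emph{any} $\tau'$ and
$\tau''$ close to $\tau$. We conclude by compactness of $[0,1]$.
\end{proof}

\begin{proposition}
\label{genuine}
Assume that $\F$ has returns. Let $Q$ be a compact connected $n$-manifold
with a formal M\"obius structure which is genuine near $\partial Q$. Then
there is $X\in\F$ such that $Q\#X$ has a M\"obius structure agreeing with
the given one near $\partial Q$.
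\end{proposition}

\begin{proof}
Add an open outer collar to $Q$, over which the structure extends, and
call the result $Q^+$. Let $D$ be a disc in the interior of $Q$, with
center $z$. Choose a collar $\Sigma\times[-1,1]$ of
$\partial D=\Sigma\times\{0\}$ in the interior of $Q$ which misses $z$
and whose positive side lies in $D$. Let $D^+$ be the union of $D$ and
this collar.

Apply Theorem~\ref{hprinciple}(1) to $V=Q^+-\{z\}$, to
$B=Q^+-\operatorname{int}Q$, and to the foliated bundle $E\to Q^+$. We
obtain a transverse map $f:V\to E$ which is formally homotopic to
$(s,F)$. It induces a M\"obius structure on $Q-\{z\}$ which is the given
one near $\partial Q$.

Since $(s,F)$ is defined on all of $D^+$, the homotopy extension property
shows that the restriction of $f$ to $\Sigma\times[-1,1]$ extends to a
formal solution on $D^+$. The pull-back of the flat bundle by this
extension is trivial, as $D^+$ is simply connected. We thus get a formal
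immersion of $D^+$ in $S^n$ which, on the collar, is a developing map
$h_0$ of the new structure. Every formal immersion of a disc is homotopic
to an embedding $h_1$. By Theorem~\ref{hprinciple}(2), the restrictions
of $h_0$ and $h_1$ to $\Sigma\times(-1,1)$ are regularly homotopic.

Lemma~\ref{homotopy} now gives a bridge $Y$ from $(h_0,0)$ to $(h_1,0)$
with summand $X\in\F$. Give $D$ the structure induced by $h_1$. The three
pieces of
\[
(Q-\operatorname{int}D)\cup Y\cup D\;\cong\;Q\#X
\]
have matching M\"obius structures.
\end{proof}

\subsection{A first class of summands}

\begin{proposition}
\label{first}
The class of all closed, connected, oriented, conformally flat
$n$-manifolds has returns.
\end{proposition}

\begin{proof}
Let $h:\Sigma\times(-1,1)\to S^n$ be an immersion. The image of
$\Sigma\times\{0\}$ misses a point. So for small $a>0$ we may regard $h$,
near $\Sigma\times[-2a,2a]$, as an immersion in $\R^n$. By
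Theorem~\ref{closing} this cylinder embeds in a closed, connected,
oriented M\"obius manifold $Z$. We orient $Z$ compatibly with
$\Sigma\times\R$.

The manifold $Y_0=Z-\Sigma\times(-a,a)$ has the collars required of a
bridge from $(h,a)$ to $(h,-a)$. Perform an oriented $0$-surgery on two
small round balls in $Y_0$, one near each boundary sphere, and call the
resulting M\"obius manifold $Y$.

Cap off the two parametrized boundary spheres of $Y_0$ and of $Y$ with
discs, to get $\widehat Y_0$ and $\widehat Y$. Both $Z$ and $\widehat Y$
are obtained from $\widehat Y_0$ by an oriented $0$-surgery, and the two
pairs of discs lie in the same components. By the disc theorem
$\widehat Y\cong Z$. Applying the disc theorem to the caps, we get
$Y\cong(\Sigma\times[0,1])\#Z$ relative to the boundary. This is the
desired return, with $c(x,t)=(x,at)$.
\end{proof}

\subsection{Reducing to a single summand}
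The summand just obtained depends on $h$. We will now build a return out
of many small moves, which range, after rescaling, in a compact family
depending only on $n$.

Put $\mu=14^{n-1}$. Choose a smooth radial function
$b:\R^{n-1}\to[0,\mu+2]$ equal to $\mu+2$ for $|y|\leq1$ and to $0$ for
$|y|\geq2$. Choose a smooth function $\lambda:[0,1]\to[0,1]$ equal to $0$
on $[0,\frac13]$ and to $1$ on $[\frac23,1]$. Let
$\Pi=\{|y|\leq3\}\times[0,1]$, and fix a smooth $n$-disc $\Delta$ in the
interior of $\Pi$ whose interior contains the box
$\{|y|\leq2\}\times[\frac13,\frac23]$. For a smooth function $w$ of $y$
define
\[
f_w:\Pi\longrightarrow\R^n,\qquad
f_w(y,t)=\bigl(y,\;w(y)+t-\lambda(t)b(y)\bigr).
\]
This map is an immersion outside the box. Let $\mathcal W$ be the set of
functions
\[
w(y)=a-\sum_{l=1}^{p}b(y-y_l),
\]
where $a$ and $p$ are integers between $0$ and $\mu$, and $|y_l|\leq6$.
It is compact in the $C^1$ topology.

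\begin{lemma}
\label{universal}
There are a closed, connected, oriented, conformally flat manifold $N_n$,
admitting an orientation-reversing diffeomorphism, and a
$C^1$-neighborhood $\mathcal U$ of $\{f_w\mid w\in\mathcal W\}$ with the
following property. For every smooth $f\in\mathcal U$ there is a M\"obius
structure on $\Delta\#N_n$ which is induced by $f$ near $\partial\Delta$.
\end{lemma}

\begin{proof}
The Jacobian matrix of $f_w$ is triangular, with diagonal
$(1,\dots,1,1-\lambda' b)$. Replacing the last entry by $1$ gives a
formal M\"obius structure on $\Delta$ which is genuine near the boundary.
By Propositions~\ref{genuine} and~\ref{first} there is a conformally flat
manifold $X_w$ such that $\Delta\#X_w$ has a M\"obius structure induced
by $f_w$ near $\partial\Delta$.

Extend this structure to an outer collar by means of $f_w$. Pulling it
back by the diffeomorphisms of Lemma~\ref{perturb}, we see that the same
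manifold $X_w$ works for all $f$ in an open $C^1$-neighborhood
$\mathcal U_w$ of $f_w$. Finitely many of these neighborhoods cover the
compact family. Let $\mathcal U$ be their union, let $X$ be the connected
sum of the corresponding $X_w$, and put $N_n=X\#\overline X$. Given
$f\in\mathcal U_w$, we pass from $\Delta\#X_w$ to $\Delta\#N_n$ by adding
the remaining summands, all of which are conformally flat.
\end{proof}

\begin{proposition}
\label{second}
The class $\{kN_n\mid k\geq0\}$ has returns.
\end{proposition}

\begin{proof}
Let $h$ be given. As before we may assume that it takes values in $\R^n$.
After a change of collar we may also assume that
$h(x,t)=\phi(x)+t\,\mathbf n(x)$ for small $t$, where $\mathbf n$ is the
unit normal of the immersion $\phi:\Sigma\to\R^n$. Give $\Sigma$ the
metric induced by $\phi$.

Let $r>0$ be small and let $\{x_i\}$ be a maximal $r$-separated subset of
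$\Sigma$. Comparing volumes, a closed ball of radius $6r$ contains at
most $\mu$ of the $x_i$. We can therefore color these points with colors
$1,\dots,\mu$ so that two points of the same color are more than $6r$
apart. Let $b_i$ be the function on $\Sigma$ given by $b(y)$ in the
coordinates $x=\exp_{x_i}(ry)$, and extended by zero. Let $\beta_j$ be
the sum of the $b_i$ of color $j$, and set
\[
u_j=r\,(1+j-\beta_1-\dots-\beta_j),\qquad 0\leq j\leq\mu .
\]
Then $u_0=r$. Every point of $\Sigma$ is within distance $r$ of some
$x_i$, and there $b_i=\mu+2$. Hence $u_\mu\leq-r$. It is thus enough to
construct, for each $j\geq1$, a bridge from the graph of $u_{j-1}$ to the
graph of $u_j$ whose summand is a sum of copies of $N_n$.

Consider the map $g_j:\Sigma\times[0,1]\to\R^n$ given by
\[
g_j(x,t)=h\bigl(x,\;u_{j-1}(x)+rt-r\lambda(t)\beta_j(x)\bigr).
\]
It is well defined for small $r$. It equals $h(x,u_{j-1}(x)+rt)$ near
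$t=0$ and $h(x,u_j(x)+r(t-1))$ near $t=1$. For each $x_i$ of color $j$,
the coordinates $(y,t)$ define a copy $\Delta_i$ of $\Delta$ in
$\Sigma\times(0,1)$. These discs are disjoint, and $g_j$ is an immersion
on a neighborhood of the complement of their interiors.

In the coordinates at $x_i$, and after composing with a similarity of
$\R^n$ of ratio $1/r$, the map $g_j$ takes the form $\psi\circ f_w$ on
$\Pi$. Here
\[
w(y)=r^{-1}u_{j-1}(\exp_{x_i}(ry)),
\]
and $\psi$ is the rescaling of $(y,t)\mapsto h(\exp_{x_i}(ry),rt)$. As
$r\to0$, the map $\psi$ tends to the identity in the $C^1$ sense on
bounded sets, uniformly in $i$. The rescaled metric of $\Sigma$ tends
smoothly to the Euclidean metric, and $w$ involves only the points of the
net within distance $5r$ of $x_i$, of which there are at most $\mu$. So
the $C^1$-distance from $w$ to $\mathcal W$ tends to zero, uniformly in
$i$ as well.

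For small $r$ all the maps $\psi\circ f_w$ therefore lie in $\mathcal U$.
By Lemma~\ref{universal}, the M\"obius structure induced by $g_j$ outside
the discs extends once each $\Delta_i$ is replaced by $\Delta_i\#N_n$.
This is the bridge we wanted.
\end{proof}

\begin{theorem}
\label{main}
Let $Q$ be a compact connected $n$-manifold with a formal M\"obius
structure which is genuine near $\partial Q$. For all sufficiently large
$k$, the manifold $Q\#kN_n$ has a M\"obius structure agreeing with the
given one near $\partial Q$.
\end{theorem}

\begin{proof}
Propositions~\ref{genuine} and~\ref{second} give this for some $k$. Since
$N_n$ is conformally flat, further copies can be added.
\end{proof}

\section{Summands of conformally flat manifolds}
\label{sec consequences}

We deduce here the two theorems of the introduction.

\begin{proof}[Proof of Theorem~A]
The first assertion follows from Lemma~\ref{destabilize} and
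Theorem~\ref{main}, and the two sufficient conditions from
Example~\ref{three}.

Conversely, assume that $M$ is oriented and that $M\#kN_n$ is conformally
flat. Then so is $M-\{pt\}$. Its holonomy defines a flat bundle $\xi$ on
$M$, since removing a point does not change the fundamental group. The
stable bundle $TM-\xi^+$ is trivial on $M-\{pt\}$, so it is the pull-back
of some $\alpha\in\pi_n(BO)$ under the map collapsing $M$ to $S^n$. We
must show that $\alpha=0$.

If $n\equiv3,5,6,7\pmod8$, the group $\pi_n(BO)$ is trivial. Let $n=4j$.
Conformally flat manifolds have trivial real Pontrjagin classes
\cite{CS}, and Pontrjagin numbers are additive under connected sum. Hence
$p_j(M)=0$. The real Pontrjagin classes of $\xi^+$ vanish because
$\xi=\xi^+\oplus\R$ is flat. So $p_j(\alpha)=0$, and $\alpha=0$ since
$p_j$ is injective on $\pi_{4j}(BO)$.

If $M$ is simply connected, $\xi$ is trivial and $\alpha$ is the
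obstruction to extending a stable parallelization of $M-\{pt\}$. It lies
in the kernel of the $J$-homomorphism, which is injective when
$n\equiv1,2\pmod8$; see \cite[Section~3]{KM} and \cite{Adams}.
\end{proof}

\begin{proof}[Proof of Theorem~B]
Let $P$ be a compact M\"obius manifold, which we may assume connected and
with non-empty boundary. Let $P^+$ be $P$ with a closed outer collar, and
let $\xi$ be its flat bundle. The double $W$ of $P^+$ is the boundary of
$P^+\times[0,1]$, with corners rounded away from $P=P\times\{1\}$. Let
$\pi:W\to P^+$ be the projection. The outward normal gives isomorphisms
\[
TW\oplus\R\;\cong\;\pi^*(TP^+\oplus\R)\;\cong\;\pi^*\xi^+ ,
\]
and near $P$ the composite is the one defined by the M\"obius structure.

The manifold $Q=W-\operatorname{int}P$ is compact and connected. By
Lemma~\ref{destabilize} it has a formal structure which is genuine near
the boundary. Theorem~\ref{main} then shows that the structure of $P$
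extends to the closed manifold $W\#kN_n$.

Applied to the complement of an open disc in $M$, this proves that (2)
implies (1). The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are
clear, and (3) implies (2) by Lemma~\ref{destabilize} and
Theorem~\ref{hprinciple}(1).
\end{proof}

\begin{example}
In dimension $4$, condition (3) asks only that $w_1$ and $w_2$ be those
of some $\xi^+$. An Enriques surface is not spin, but its class $w_2$ is
the square of $w_1(\lambda)$, where $\lambda$ is the line bundle of its
double cover. Taking $\xi^+=\lambda\oplus\lambda\oplus\R^3$, we see that
it is a summand of a closed conformally flat manifold. The projective
plane $\C P^2$ is not.
\end{example}

\begin{corollary}
Let $n\geq4$ and let $\pi$ be a finitely presented group. For all large
$k$, the free product of $\pi$ with $k$ copies of $\pi_1(N_n)$ is the
fundamental group of a closed conformally flat $n$-manifold.
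\end{corollary}

\begin{proof}
Embed a presentation complex for $\pi$ in $\R^{n+1}$. The boundary of a
smooth regular neighborhood is stably parallelizable and has fundamental
group $\pi$. Apply Theorem~A.
\end{proof}

\begin{remark}
The manifold $N_n$ comes from a compactness argument, and we have no
explicit description of it and no bound on $k$. We also do not know
whether the hypothesis of Theorem~A is necessary for all $M$ when
$n\equiv1,2\pmod 8$.
\end{remark}

\section{Fillings and the Bloch invariant}
\label{sec fillings}

In this last section all manifolds are oriented. Let $G_0$ be the group
$SO^+(n+1,1)$ with the discrete topology, and let $\M$ be the Thom
spectrum of the virtual bundle $\R^{n+1}-\xi^+$ over $BG_0$. By the
Pontrjagin--Thom theorem, $\pi_d\M$ is the bordism group of closed
$d$-manifolds with a flat $G_0$-bundle $\xi$ and a stable isomorphism of
the tangent bundle with $\xi^+$.

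Let $V$ be a closed $(n-1)$-manifold. A M\"obius structure on
$V\times(-1,1)$ thus defines a fundamental class
$[V]_\M\in\pi_{n-1}\M$, a twisted version of the stable homotopy
orientation used in \cite{MPS}. A \emph{filling} is a compact oriented
M\"obius manifold with boundary $V$ and with collar
$V\times(-\varepsilon,0]$.

\begin{theorem}
\label{filling}
A M\"obius structure on $V\times(-1,1)$ has a filling if and only if
$[V]_\M=0$.
\end{theorem}

\begin{proof}
A filling is a null-bordism. Conversely, Lemma~\ref{destabilize} turns a
null-bordism into a formal M\"obius structure which is the given one near
the boundary. Apply Theorem~\ref{main} to each component.
\end{proof}

Long and Reid showed that the $\eta$-invariant obstructs a hyperbolic
$3$-manifold $V$ from being the geodesic boundary of a hyperbolic
$4$-manifold \cite{LR}. For conformally flat fillings, and up to
multiples, we can give a necessary and sufficient condition. It involves
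the Bloch invariant $\beta(V)\in\mathcal B(\C)$ of Neumann and Yang
\cite{NY} and its complex conjugate.

\begin{corollary}
Let $V$ be a closed oriented hyperbolic $3$-manifold. Some non-empty
disjoint union of copies of $V$ is the oriented, totally geodesic
boundary of a compact oriented conformally flat $4$-manifold if and only
if $\beta(V)+\overline{\beta(V)}=0$ in $\mathcal B(\C)\otimes\Q$.
\end{corollary}

\begin{proof}
A totally geodesic hypersurface develops into a round sphere. So, by
Liouville's theorem, we are asking for a filling of copies of the
M\"obius structure on $V\times(-1,1)$ given by
$\Hy^3\subset S^3\subset S^4$. Its holonomy lies in
$SO^+(3,1)\subset G_0=SO^+(5,1)$. The Hurewicz and Thom isomorphisms give
$\pi_3\M\otimes\Q\cong H_3(G_0;\Q)$. By Theorem~\ref{filling}, a multiple
of $V$ has a filling exactly when the image of $[V]$ in this group is
zero.

The Bloch--Wigner sequence identifies $H_3(SL_2\C;\Q)$ with
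$\mathcal B(\C)\otimes\Q$ \cite{DS}. Under this identification the class
in question is $i_*\beta(V)$, where $i:SL_2\C\to G_0$ is the standard
map. Complex conjugation acts on $SO^+(3,1)$ as conjugation by a
reflection, and this reflection extends to an element of $G_0$. Hence
$2i_*\beta(V)=i_*(\beta(V)+\overline{\beta(V)})$, and the condition is
sufficient.

For the converse, the double cover of $G_0$ is the quaternionic group
$SL_2\mathbb H\subset SL_4\C$, which has the same rational homology as
$G_0$. The induced representation of $SL_2\C$ on $\C^4$ is the sum of the
standard representation and its conjugate. As $SL_2\C$ is perfect, the
K\"unneth formula shows that $i_*\beta(V)$ maps to the image of
$\beta(V)+\overline{\beta(V)}$ in $H_3(SL\,\C;\Q)$. Finally
$H_3(SL_2\C;\Q)\to H_3(SL\,\C;\Q)$ is injective \cite{Sah}.
\end{proof}

\end{document}
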